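\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\g}{\mathfrak g}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\Cas}{\mathsf C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
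\newtheorem{Remark}[Lemma]{Remark}
\newtheorem{Example}[Lemma]{Example}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title[Coulomb Gauge on Closed Surfaces]{Quantum Yang-Mills Theory in Two Dimensions:\\ Coulomb Gauge on Closed Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Yang-Mills theory on a closed surface has both an exact construction and an expansion in Feynman diagrams. We prove that the Faddeev-Popov expansion in Coulomb (Landau) gauge gives the small coupling asymptotics of the exact theory to all orders. The result holds in every genus, for every compact connected gauge group, and for arbitrary products of regular Wilson loops. It includes the contributions of reducible flat connections and of singular points of the moduli space. With heat-kernel regularization no infinite renormalization of Wilson loop expectations is needed, but a finite mass counterterm is, and its coefficient is $(\log 2)/8\pi$. For a nonabelian group and any other coefficient, the expansion on $S^2$ is wrong at second order and depends on the gauge-fixing metric. This corrects a theorem of Nguyen on Coulomb gauge, and extends the comparison with the exact theory from simple curves on the sphere to all regular loops on all closed oriented surfaces.
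\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Sigma$ be a closed, connected, oriented Riemannian surface of genus $h$. Let $G$ be a compact connected Lie group, with an invariant inner product on its Lie algebra $\g$. The Yang-Mills action of a $G$-connection $A$ is
\[
S_{YM}(A)=\frac1{2\lam}\int_\Sigma\ip{F_A\wedge *F_A}.
\]
We scale the area form $\sigma$ to have total mass one, so that $\lam$ is the dimensionless coupling.

This action has been quantized in two ways. The first produces a probability measure out of heat kernels on $G$ \cite{Mig,Dri,Wit1,Sen,Levy}. The second is the method used for gauge theories in all dimensions: fix a gauge, expand about a flat connection, and renormalize the Feynman diagrams. The standard covariant choice is Coulomb gauge, also called Landau gauge. In it the theory has cubic and quartic vertices and interacting ghosts. Since both quantizations exist in two dimensions, one can ask the following.

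\medskip
\noindent\textbf{Question:} \textit{Does renormalized perturbation theory in Coulomb gauge give the small coupling asymptotics of the exact theory, for every Wilson loop on every closed surface?}
\medskip

The closest earlier work is that of Nguyen \cite{Ngu}, who defined the Coulomb gauge expansion on $S^2$ with a heat-kernel regulator. His Theorem 1 asserts that (i) this expansion is finite without counterterms and does not depend on the gauge-fixing metric, (ii) it equals the expansion in holomorphic gauge, and (iii) for simple closed curves it is asymptotic to the exact expectation. The last part rests on a computation for circles by Giombi and Pestun \cite{GP}. Nguyen conjectured that (iii) holds for general loops, and he posed the extension to higher genus, where there are zero modes, as an open problem \cite[Section 5]{Ngu}.

In positive genus, the limit $\lam\to0$ of the exact measure was studied by Forman \cite{For}, Sengupta \cite{Sen} and Liu \cite{Liu}, and recently at the level of random connections by Dang and Nohra \cite{DN}. Witten \cite{Wit2} analyzed the expansion of the partition function, and Griguolo \cite{Gri} that of contractible simple loops on the torus. Iraso and Mnev \cite{IM} recovered the exact partition function from perturbation theory, in gauges adapted to a decomposition of $\Sigma$ into simple pieces.

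We answer the Question affirmatively. To state the result, let $\cM$ be the moduli space of flat $G$-connections on $\Sigma$, of all bundle types. Write $Z_\lam(O)$ for the exact unnormalized expectation of an observable $O$, and $\ip{O}_\Sigma=Z_\lam(O)/Z_\lam(1)$. For a flat connection $a$, let $G_a$ be its stabilizer and let $\cH^j$ be the space of harmonic $j$-forms with values in the adjoint bundle. The quadratic map
\[
\mu:\cH^1\to\cH^0,\qquad \mu(b)=\text{the harmonic part of }\tfrac12*[b\wedge b],
\]
describes $\cM$ near $a$. In Section \ref{Sec:Def} we define $\cZ_\eps(W;b)$, the sum of the Coulomb gauge Feynman diagrams about $a$, with heat-kernel cutoff $\eps$ and with the zero mode $b\in\cH^1$ held fixed. We allow a mass counterterm: the quantity
\[
\frac m2\int_\Sigma\ip{(A-a)\wedge *\Cas(A-a)},\qquad \Cas=-\sum_k(\ad e_k)^2,
\]
is subtracted from the action. Here and below $e_k$ is an orthonormal basis of $\g$, or of a fiber of the adjoint bundle. Put
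\[
m_0=\frac{\log2}{8\pi},
\]
and let $\rho$ be half the sum of the positive roots. Volumes of groups are Riemannian volumes.

\begin{MainThm}\label{Thm1}
Take $m=m_0$. For every flat connection $a$ there are $r>0$ and an open neighborhood $\cU_a$ of $[a]$ in $\cM$ with the following properties.
\begin{enumerate}
\item For every polynomial observable $W$, in particular for every product of regular Wilson loops, the regulator can be removed:
\[
\lim_{\eps\to0}\cZ_\eps(W;b)=e^{-|\mu(b)|^2/2\lam}\sum_{n\ge0}\lam^nw_n(W;b).
\]
Each $w_n(W;b)$ is a power series in $b$ that converges for $|b|\le 2r$. It extends by continuity from polynomial observables to smooth ones.
\item Let $O$ be a smooth observable with $\supp O\cap\cM\subset\cU_a$. For every $n$, as $\lam\to0$,
\begin{equation}\label{eq:main}
Z_\lam(O)=c_\lam\left(\int_{|b|<r}e^{-|\mu(b)|^2/2\lam}\sum_{l<n}\lam^lw_l(O;b)\,db+O(\lam^n)\right).
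\end{equation}
Here $db$ is Lebesgue measure for the $L^2$ norm, and
\[
c_\lam=\frac{\vol(G)^{2-2h}\,e^{\lam|\rho|^2/2}}{\vol(G_a)\,(2\pi\lam)^{\dim G_a/2}}.
\]
\item For every product $W$ of regular Wilson loops, $Z_\lam(W)$ has a complete asymptotic expansion in terms $\lam^s(\log\lam)^i$ with $s$ rational. It is obtained by summing \eqref{eq:main} over a finite partition of unity on $\cM$. Thus Coulomb gauge perturbation theory computes $\ip{W}_\Sigma$ to all orders. The resulting expansion is independent of the gauge-fixing metric and of the partition of unity.
\end{enumerate}
\end{MainThm}

No smoothness of $\cM$ is assumed. At a singular point the zero modes are not Gaussian, and they are integrated against the quartic weight in \eqref{eq:main}.

On $S^2$ there are no harmonic $1$-forms, and we write
\[
\ip{W}_{C,m}=\lim_{\eps\to0}\cZ_\eps(W)/\cZ_\eps(1).
\]
For $m=0$ this is the Coulomb gauge expectation of \cite{Ngu}. The next theorem shows that the counterterm cannot be omitted.

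\begin{MainThm}\label{Thm2}
Let $\Sigma=S^2$, with any metric of area one.
\begin{enumerate}
\item For every $m$ and every product $W$ of regular Wilson loops, $\ip{W}_{C,m}$ exists as a formal power series in $\lam$. The series $\ip{W}_{C,m_0}$ is the asymptotic series of $\ip{W}_{S^2}$.
\item Let $W$ be the trace, in a representation $V$, of the holonomy around a regular simple curve bounding a region $R$. Put $u=1_R-\sigma(R)$ and $c_V=-\sum_k\tr_V(e_k\cdot\Cas e_k)$. Then
\begin{equation}\label{eq:anomaly}
\ip{W}_{C,m}-\ip{W}_{C,m_0}=\frac{m_0-m}{2}\,c_V\,\lam^2\int_{S^2}u\,\Delta^{-1}u\;\sigma+O(\lam^3).
\end{equation}
\item Suppose that $[\g,\g]$ acts nontrivially on $V$ and that $m\neq m_0$. Then, for $W$ as in (ii), $\ip{W}_{C,m}$ is not asymptotic to $\ip{W}_{S^2}$. For a great circle and the round area form, it takes different values for different metrics with that area form.
\end{enumerate}
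\end{MainThm}

Taking $m=0$, we see that parts (i) and (ii) of \cite[Theorem 1]{Ngu} do not hold as stated when $G$ is nonabelian. The finiteness assertion is correct, but metric independence is not. The equality with holomorphic gauge fails for a circle on the round sphere, where holomorphic gauge does give the exact series \cite{GP}. Remark \ref{Rem:gap} explains where the finite term is lost. With the counterterm, Theorem \ref{Thm1} restores metric independence and extends it to all genera. Our proofs do not use holomorphic gauge or the results of \cite{Ngu}.

The proof has two steps. In the first, we show that the regulated ghost determinant is exactly the Jacobian of a regulated version of the map $A\mapsto F_A$. This is a Nicolai map \cite{Nic}; formal, unregulated versions of it were used in two-dimensional gauge theory by Blau and Thompson \cite{BT}. After this change of variables there remain only tree diagrams driven by white noise and one extra vertex, which converges to a mass term. A finite mass renormalization is also needed for gauge covariance in the stochastic quantization of the theory \cite{CCHS}.

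In the second step we observe that each coefficient of the expansion is a polynomial in the area measure, so that it can be computed when the area is concentrated at finitely many points. The tree diagrams then sum to a flat connection on a punctured surface, and taking holonomy is a symplectic map. This is a Coulomb gauge analogue of the symplectic nature of the monodromy map for Fuchsian connections \cite{Hit}. Related tree integrals occur in \cite{AT}. We also use the quadratic local model of $\cM$ \cite{GM,Hue}, Jeffrey's extended moduli spaces \cite{Jef}, and the relation between Liouville and Haar measure \cite{Wit1,AMW}.

Section \ref{Sec:Measure} recalls the exact theory. Section \ref{Sec:Pert} defines the Feynman expansion and removes the regulator. Section \ref{Sec:Asymp} compares the two and completes the proofs, and Section \ref{Sec:Disc} lists some questions that remain open. The appendices contain a volume computation and the kernel estimates.

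\section{2D Yang-Mills Measure}\label{Sec:Measure}

Let $\Gamma\subset\Sigma$ be a graph whose edges are smooth embedded closed arcs and whose faces are open disks. A family of loops is \textit{regular} if its members are concatenations of edges of such a graph. Let $G^\Gamma$ be the space of assignments of group elements to the oriented edges, reversed edges receiving inverse elements. An \textit{observable} is a smooth function on $G^\Gamma$ that is invariant under gauge transformations at the vertices. It is \textit{polynomial} if it is a finite sum of matrix coefficients. Products of Wilson loops are polynomial, and polynomial observables are dense in the $C^\infty$ topology. We write $O(A)$ for the value of $O$ on the parallel transports of a connection $A$. We identify $\cM$ with the set of gauge classes in $G^\Gamma$ that have trivial holonomy around every face.

Let $K_t$ be the kernel of $e^{-t\Delta_G/2}$ with respect to the Haar probability measure. Let $\tau$ be a probability measure on $\Sigma\setminus\Gamma$ that gives positive mass to every face $F$.

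\begin{Definition}
We set
\[
Z^\tau_\lam(O)=\int_{G^\Gamma}O(g)\prod_FK_{\lam\tau(F)}(g_{\partial F})\,dg,\qquad Z_\lam=Z^\sigma_\lam,
\]
where $dg$ is the Haar probability measure.
\end{Definition}

This quantity is unchanged by subdivision of $\Gamma$ \cite{Wit1,Levy}, and it depends on $\tau$ only through the masses $\tau(F)$. The character expansion of $Z_\lam(1)$ has positive terms, and the trivial character contributes $1$. Hence $Z_\lam(1)\ge1$.

Put
\[
J(X)={\det}^{1/2}\left(\frac{\sinh(\ad X/2)}{\ad X/2}\right).
\]
Uniformly for $X$ in a small neighborhood of $0$ in $\g$, we have \cite[Section 7.2]{Cam}
\begin{equation}\label{eq:heat}
J(X)K_t(e^X)=\vol(G)\,e^{t|\rho|^2/2}\,\frac{e^{-|X|^2/2t}}{(2\pi t)^{\dim G/2}}+O(e^{-c/t}).
\end{equation}
Outside any neighborhood of the identity, $K_t=O(e^{-c/t})$.

We shall need the case of an atomic measure $\tau=\sum_{i=1}^ns_i\delta_{q_i}$ with all $s_i>0$. Remove a small disk around each $q_i$ to get a surface $\Sigma'$, and choose a base point on each boundary circle. Let $\cR$ be the space of homomorphisms to $G$ from the fundamental groupoid of $\Sigma'$ on these base points. This groupoid is free of rank $2h+2n-2$, so a basis identifies $\cR$ with $G^{2h+2n-2}$. The product Riemannian measure $d\!\vol$ does not depend on the basis, because Nielsen moves preserve it. Let $g_i:\cR\to G$ be the holonomy around the $i$th boundary circle.

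\begin{Lemma}\label{Lem:atomic}
We have
\[
Z_\lam^\tau(O)=\vol(G)^{2-2h-2n}\int_{\cR}O\prod_{i=1}^nK_{\lam s_i}(g_i)\,d\!\vol.
\]
\end{Lemma}

\begin{proof}
Subdivide $\Gamma$ so that every face contains exactly one $q_i$. Then $\Sigma'$ retracts onto $\Gamma$. After gauge fixing along spanning trees, the normalized measures on $G^\Gamma$ and $\cR$ both become Haar measure on $\mathrm{Hom}(\pi_1\Sigma',G)$. The integrands agree.
\end{proof}

The measure $d\!\vol$ has a symplectic description. Parametrize each oriented boundary circle by $s\in\R/\mathbb Z$, with base point $s=0$.

\begin{Lemma}\label{Lem:Liouville}
Let a manifold of dimension $\dim\cR$ parametrize a smooth family of flat connections $A$ on $\Sigma'$. Suppose that in a fixed trivialization over the boundary, $A=Y_i\,ds$ on the $i$th circle, where $Y_i\in\g$ is small and depends only on the parameters. Let
\[
\Omega(u,v)=\int_{\Sigma'}\ip{\partial_uA\wedge\partial_vA}.
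\]
Then the pullback of $d\!\vol$ under the holonomy map equals $\prod_iJ(Y_i)$ times the Liouville density of $\Omega$.
\end{Lemma}

This is a form of the results of \cite{AMW}. We give a direct proof in Appendix \ref{App:vol}.

\section{Perturbation Theory}\label{Sec:Pert}

\subsection{Definition of Coulomb gauge}\label{Sec:Def}

Fix a flat connection $a$ on a principal bundle $\mathcal P$. Forms take values in $\ad\mathcal P$, and $(\cdot,\cdot)$ is the $L^2$ product. Let $\Delta$ be the Laplacian of $d_a$, with $\Delta^{-1}$ defined to be zero on harmonic forms. On $0$-forms, let $\Pi$ be the projection onto $\cH^0$ and let $E_t=e^{-t\Delta}$. The space $\cH^0$ consists of the parallel sections and is the Lie algebra of $G_a$. Put
\[
B=-*d_a\Delta^{-1},\qquad N(\alpha)=\tfrac12*[\alpha\wedge\alpha].
\]
The operator $B$ maps $0$-forms to coexact $1$-forms, and $*d_aB=1-\Pi$. Also $\mu(b)=\Pi N(b)$.

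The connection $A=a+\alpha$ is in \textit{Coulomb gauge} if $d_a^*\alpha=0$. This means that $\alpha=b+\beta$ with $b\in\cH^1$ and $\beta$ coexact. Then $*F_A=*d_a\beta+N(\alpha)$. Introduce Faddeev-Popov ghosts $\omega,\bar\omega$ orthogonal to $\cH^0$. The interaction is
\begin{equation}\label{eq:I}
I=-\frac1\lam\big(*d_a\beta,N(\alpha)\big)-\frac1{2\lam}\|N(\alpha)\|^2-\frac1\lam\big(\bar\omega,d_a^*[\alpha,\omega]\big)+\frac m2(\alpha,\Cas\alpha)+\lam\kappa_\eps.
\end{equation}
The number $\kappa_\eps$ is a vacuum energy, which we fix in Proposition \ref{Prop:limit}. It is the same for all $a$, so it cancels from normalized expectations.

Both propagators are regulated by replacing $\Delta^{-1}$ with $\int_\eps^\infty e^{-t\Delta}dt$. Thus the ghost propagator is $\lam\Delta^{-1}E_\eps$, and the propagator of $\beta$ is $\lam P_\eps$, where
\[
P_\eps=BE_\eps B^*.
\]

\begin{Definition}
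For a polynomial observable $W$, expand $W(a+\alpha)$ in iterated integrals of $\alpha$ along the edges of $\Gamma$. Then $\cZ_\eps(W;b)$ is the sum of all complete Wick contractions of the fields $\beta,\omega,\bar\omega$ in $W(a+\alpha)e^I$. The zero mode $b$ is not contracted.
\end{Definition}

Give every field, including $b$, degree one, and give $\lam$ degree two. Each term of $I$ has positive degree, so there are finitely many diagrams in each degree. Identities and limits involving $\cZ_\eps$ are understood degree by degree.

The factor $c_\lam$ in \eqref{eq:main} is the one suggested by the formal path integral. The nonzero spectra of $\Delta$ on $0$-forms and on coexact $1$-forms agree, so the free determinants cancel. What remains, up to a factor that is the same for all $a$, is the contribution of the stabilizer. This explanation is not used in the proofs.

\subsection{The ghost determinant is a Jacobian}

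\begin{Lemma}\label{Lem:iso}
Let $\beta,\beta'$ be smooth coexact $1$-forms and let $b$ be harmonic. Then
\[
\int\ip{\beta\wedge\beta'}=\int\ip{b\wedge\beta}=0,\qquad \Pi N(b+\beta)=\mu(b).
\]
\end{Lemma}

\begin{proof}
Write $\beta=*d_af$ and $\beta'=*d_af'$. Then $\ip{\beta\wedge\beta'}=d\ip{f,d_af'}$. The form $\ip{b\wedge\beta}$ is exact because $d_a*b=0$. For $\phi\in\cH^0$ we have $(\phi,N(\alpha))=\frac12\int\ip{[\phi,\alpha]\wedge\alpha}$. Since $\ad\phi$ preserves both harmonic and coexact forms, only the term quadratic in $b$ survives.
\end{proof}

Let $\xi$ be white noise with values in $\ad\mathcal P$ and covariance $\lam$. Let $\alpha_\eps$ be the formal solution of
\begin{equation}\label{eq:tree}
\alpha_\eps=b+BE_{\eps/2}\xi-BE_\eps N(\alpha_\eps),
\end{equation}
and put
\[
V_\eps(\alpha)=\tfrac12\big(N(\alpha),(1-E_\eps)N(\alpha)\big).
\]

\begin{Lemma}\label{Lem:Nicolai}
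For every $\eps>0$,
\begin{equation}\label{eq:Nicolai}
\cZ_\eps(W;b)=e^{-|\mu(b)|^2/2\lam}\;
\E\Big[W(a+\alpha_\eps)\,e^{-V_\eps(\alpha_\eps)/\lam+\frac m2(\alpha_\eps,\Cas\alpha_\eps)+\lam\kappa_\eps}\Big].
\end{equation}
\end{Lemma}

\begin{proof}
Replace $E_t$ by $E_t1_{[0,L]}(\Delta)$ throughout. At fixed $\eps$ all the regulated kernels converge in $C^\infty$ as $L\to\infty$. It therefore suffices to prove the identity for finite $L$.

Let $\mathcal V$ be the span of the eigenfunctions with eigenvalues in $(0,L]$. We can write $\beta=BE_{\eps/2}\eta$, with $\eta$ a Gaussian vector in $\mathcal V$ of covariance $\lam$. Contracting the ghosts gives
\[
{\det}_{\mathcal V}\big(1+\Delta^{-1}E_\eps M_\alpha\big),\qquad M_\alpha f=d_a^*[\alpha,f].
\]
Consider the change of variables
\[
\xi=\eta+E_{\eps/2}(1-\Pi)N(\alpha),\qquad \alpha=b+BE_{\eps/2}\eta.
\]
Because $d_a^*\alpha=0$, we have $M_\alpha f=-*[\alpha\wedge*d_af]$, and hence $*[\alpha\wedge Bf]=M_\alpha\Delta^{-1}f$. So the Jacobian of $\eta\mapsto\xi$ is
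\[
{\det}_{\mathcal V}\big(1+E_{\eps/2}(1-\Pi)M_\alpha\Delta^{-1}E_{\eps/2}\big).
\]
By cyclicity this is the ghost determinant.

Next, $*d_a\beta=E_{\eps/2}\eta$. Completing the square and using Lemma \ref{Lem:iso}, we get
\[
\|\eta\|^2+2\big(*d_a\beta,N(\alpha)\big)+\|N(\alpha)\|^2=\|\xi\|^2+2V_\eps(\alpha)+|\mu(b)|^2.
\]
In terms of $\xi$, the form $\alpha$ solves \eqref{eq:tree}. The map $\eta\mapsto\xi$ is the identity plus terms of higher degree, and finite-dimensional formal Gaussian integrals obey the change of variables formula for such maps. This gives \eqref{eq:Nicolai}.
\end{proof}

\subsection{Removal of the regulator}

Write $|x-y|$ for the Riemannian distance, and let $\ell(t)=1+|\log t|$. A superscript $0$ marks the kernel for the trivial real line bundle. Near the diagonal we regard such a kernel as acting on $\ad\mathcal P$ through the parallel transport of $a$. Nearby cotangent spaces are identified by Levi-Civita transport. The following estimates are proved in Appendix \ref{App:kernel}.

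\begin{Lemma}\label{Lem:kernels}
The following hold uniformly for $0\le\eps\le1$.
\begin{enumerate}
\item For $j=0,1$ we have $|\nabla^j(BE_\eps)(x,y)|\le C|x-y|^{-1-j}$. Moreover
\[
|P_\eps(x,y)|\le C\ell(|x-y|+\sqrt\eps),\qquad|\nabla P_\eps(x,y)|\le C|x-y|^{-1}.
\]
The same bounds hold for the untwisted kernels. Off the diagonal, all these kernels converge as $\eps\to0$.
\item Near the diagonal, $BE_\eps-(BE_\eps)^0$ and $R_\eps:=P_\eps-P_\eps^0$ are bounded in $C^1$, and they converge in $C^1$ as $\eps\to0$.
\item For $\eps>0$, in an orthonormal frame at $x$,
\[
P^0_\eps(x,x)-\int_{|x-y|<\eps^{1/3}}E_\eps^0(x,y)P^0_\eps(x,y)\,\sigma(dy)=m_0\cdot\mathrm{id}+O(\eps^{1/4}).
\]
\end{enumerate}
\end{Lemma}

\begin{Proposition}\label{Prop:limit}
For every $m$ there is a choice of $\kappa_\eps$, independent of $a$, for which $\lim_{\eps\to0}\cZ_\eps(W;b)$ exists. The limit is the diagrammatic expansion of
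\begin{equation}\label{eq:limit}
e^{-|\mu(b)|^2/2\lam}\;\E\Big[W(a+\alpha)\,e^{\frac{m-m_0}2(\alpha,\Cas\alpha)}\Big],\qquad\alpha=b+B\xi-BN(\alpha),
\end{equation}
where a propagator joining a vertex $x$ to itself is read as $\lam R_0(x,x)$. All the integrals in this expansion converge absolutely.
\end{Proposition}

\begin{proof}
\noindent\underline{Step 1: the diagrams.} Iterating \eqref{eq:tree} expands $\alpha_\eps$ in binary trees. A diagram for \eqref{eq:Nicolai} thus has three kinds of root vertices:
\begin{itemize}
\item points of $\Gamma$, coming from $W$, with one leg each;
\item mass vertices, with two legs;
\item $V$-vertices, which are pairs of points $x,y$ with two legs at each point, weighted by the kernel of $1-E_\eps$.
\end{itemize}
Each leg is either a leaf or a \textit{tree edge} $BE_\eps$ leading to a cubic vertex $N$, which has two further legs. Each leaf is either $b$ or is joined to another leaf by a propagator $\lam P_\eps$. Call a propagator \textit{short} if both of its ends are at the same vertex, and \textit{long} otherwise.

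At a cost of $O(\eps^\infty)$, we replace the weight of each $V$-vertex by $(\delta-E^0_\eps)(x,y)$ restricted to $|x-y|<\eps^{1/3}$. We split each short propagator as $P^0_\eps+R_\eps$ and call the first summand \textit{singular}. A singular propagator with both ends on the same factor $N$ contributes zero, because $[e_k,e_k]=0$. So singular propagators occur only at mass vertices and between the two factors of a $V$-vertex. Each of them is $O(|\log\eps|)$.

\smallskip
\noindent\underline{Step 2: a uniform bound.} Integrate the points of $\Gamma$ against arc length, the mass and cubic vertices against $\sigma$, and the $V$-vertices against $(\delta+E^0_\eps)(x,y)\sigma(dx)\sigma(dy)$. For a fixed diagram and $\nu>0$ small enough, we claim that
\begin{equation}\label{eq:Holder}
\int\prod_{\text{tree edges}}|z-z'|^{-1-\nu}\prod_{\text{long propagators}}|z-z'|^{-\nu}\le C
\end{equation}
uniformly in $\eps$. Here $z,z'$ are the ends of the edge in question.

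The first product is bounded in $L^{3/2}$ when $\nu<1/3$. To see this, integrate out the cubic vertices one at a time, from the leaves to the roots. If there are $L$ long propagators, then each factor of the second product is bounded in $L^{3L}$ when $3L\nu<1$. Indeed, its ends lie at different vertices, each point of a $V$-vertex has marginal $2\sigma$, and a ball of radius $t$ meets $\Gamma$ in length $O(t)$. H\"older's inequality now gives \eqref{eq:Holder}. The argument still applies if some ends are moved from the point $y$ of a $V$-vertex to its point $x$.

\smallskip
\noindent\underline{Step 3: collapsing the $V$-vertices.} Suppose that a kernel $k$ satisfies $|k|\le C\dist^{-s}$ and $|\nabla k|\le C\dist^{-s-1}$. Then
\[
|k(x,z)-k(y,z)|\le C|x-y|^{\nu/2}\big(|x-z|^{-s-\nu/2}+|y-z|^{-s-\nu/2}\big).
\]
By Lemma \ref{Lem:kernels}(i), this applies with $s=1$ to tree edges and with $s=\nu/2$ to long propagators. The factors $b$ and $R_\eps$ are uniformly Lipschitz.

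At each $V$-vertex, move the ends from $y$ to $x$ one at a time, except for those of singular propagators. By \eqref{eq:Holder}, the total error is $O(\eps^{\nu/6})$ times a power of $|\log\eps|$. The integral over $y$ now involves only the weight and the singular propagators. There are three cases.

If there is no singular propagator, then this integral is $O(\eps^\infty)$, because $E^0_\eps$ has mass one.

If there is exactly one, we use Lemma \ref{Lem:kernels}(iii). The derivative of $N$ at $\alpha$ is $*[\alpha\wedge\cdot\,]$. Let $\theta^1,\theta^2$ be an orthonormal coframe. Up to a relative error $O(\eps^{1/4})$, the vertex $V_\eps/\lam$ becomes
\[
\frac{m_0}2\int_\Sigma\sum_{j,k}\big|*[\alpha\wedge\theta^je_k]\big|^2\,\sigma=\frac{m_0}2(\alpha,\Cas\alpha),
\]
with no singular propagator joining its two legs.

If there are two, the vertex is a disconnected vacuum diagram of order $\lam$. The same is true of a mass vertex with a singular propagator. These two constants involve only untwisted kernels and the structure constants of $\g$, so they do not depend on $a$. They exponentiate, and we choose $\kappa_\eps$ to cancel them.

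\smallskip
\noindent\underline{Step 4: the limit.} Up to errors that tend to zero, we are left with the regulated diagrams of \eqref{eq:limit}, in which no singular propagator occurs. They converge by Lemma \ref{Lem:kernels}, the bound \eqref{eq:Holder} and dominated convergence.
\end{proof}

\begin{Remark}\label{Rem:gap}
The value of $m_0$ can be checked in flat momentum space. Put $f=e^{-\eps k^2}$. At zero external momentum, the quartic tadpole, the gauge field loop and the ghost loop contribute $\frac12f$, $-f^2$ and $\frac12f^2$ to the mass, each integrated against $\Cas\,d^2k/(2\pi)^2k^2$. The logarithmic divergences cancel, but the sum does not vanish:
\[
\frac12\int\frac{f-f^2}{k^2}\frac{d^2k}{(2\pi)^2}=\frac{\log2}{8\pi}.
\]
In \cite[Section 3.4]{Ngu} these diagrams are computed only up to finite terms. In the proof of metric independence \cite[Section 3.2]{Ngu}, the regulated Batalin-Vilkovisky bracket is replaced by its limit before the Feynman integrals are evaluated. Finiteness of the diagrams does not justify this exchange of limits, and Theorem \ref{Thm2} shows that it fails.
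\end{Remark}

\subsection{Zero modes and point sources}

From now on $m=m_0$, until Section \ref{Sec:Thm2}. We first sum the insertions of $b$. There is $r>0$ such that for $b\in\cH^1\otimes\mathbb C$ with $|b|\le3r$, the equation
\[
\alpha_b=b-BN(\alpha_b)
\]
has a unique small solution in $C^0$. It is given by the contraction principle, is holomorphic in $b$, and is smooth on $\Sigma$ by elliptic regularity. After decreasing $r$, the Neumann series for
\[
B_b=\big(1+B*[\alpha_b\wedge\cdot\,]\big)^{-1}B
\]
converges, and its kernel satisfies
\begin{equation}\label{eq:Bb}
|B_b(x,y)-B(x,y)|\le C\ell(|x-y|).
\end{equation}
Writing $\alpha=\alpha_b+\psi$ transforms the equation $\alpha=b+B(\xi-N(\alpha))$ into
\begin{equation}\label{eq:psi}
\psi=B_b\big(\xi-N(\psi)\big).
\end{equation}

Let $Q=\{q_1,\dots,q_n\}\subset\Sigma\setminus\Gamma$. For $X=(X_i)$ with $X_i\in(\ad\mathcal P)_{q_i}$, put $\xi_X=\sum_iX_i\delta_{q_i}$. Near $q_i$ we use a flat trivialization for $a$ and a conformal coordinate $z$ centered at $q_i$, with argument $\vartheta$. Green's function is $-\frac1{2\pi}\log|z|$ plus a smooth term, so
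\[
B\xi_X=X_i\frac{d\vartheta}{2\pi}+O(1)\quad\text{near }q_i.
\]
Let $\mathcal X$ be the Banach space of continuous $1$-forms on $\Sigma\setminus Q$ that are $O(\dist(\cdot,Q)^{-1/4})$.

\begin{Lemma}\label{Lem:sources}
For real $b$ with $|b|<3r$, and for $X$ small depending on $Q$, the equation $\alpha=b+B(\xi_X-N(\alpha))$ has a solution $\alpha(b,X)$ with $\alpha(b,0)=\alpha_b$. The map $(b,X)\mapsto\alpha(b,X)-B\xi_X$ is real-analytic with values in $\mathcal X$. The solution is $G_a$-equivariant, and it is jointly smooth away from $Q$.
\end{Lemma}

\begin{proof}
Put $\psi=B_b\xi_X+\psi'$ in \eqref{eq:psi}. By \eqref{eq:Bb}, we have $B_b\xi_X-B\xi_X\in\mathcal X$. Since $d\vartheta\wedge d\vartheta=0$, it follows that $N(\psi)=O(\dist(\cdot,Q)^{-5/4})$ for $\psi'\in\mathcal X$. The operator $B_b$ maps such functions into $\mathcal X$. Hence $-B_bN(\psi)$ is a bounded quadratic function of $(X,\psi')$ with values in $\mathcal X$, and it is analytic in $b$. The contraction principle gives a unique small solution $\psi'$. Equivariance follows from uniqueness. Away from $Q$, the equations for $d_a\alpha$ and $d_a^*\alpha$ form an elliptic system, and this gives smoothness.
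\end{proof}

By uniqueness, adding a point with $X_i=0$ does not change the solution. For $v\in(\ad\mathcal P)_q$, write $\partial_{v\delta_q}$ for the derivative of $O(a+\alpha(b,X))$ in the direction of the source $v\delta_q$. Products of these derivatives are evaluated at $X=0$, so that the result is a function of $b$. Let $\tau$ be either $\sigma$ or a finitely supported probability measure on $\Sigma\setminus\Gamma$. For $\phi\in\cH^0$ define
\[
\partial_{\phi\tau}=\int\partial_{\phi(q)\delta_q}\,\tau(dq),\qquad
\cL_\tau=\frac12\int\sum_k\partial_{e_k\delta_q}^2\,\tau(dq)-\frac12\sum_\phi\partial_{\phi\tau}^2,
\]
where the last sum runs over an orthonormal basis of $\cH^0$.

\begin{Lemma}\label{Lem:integrable}
Apply to a smooth observable $O$ a product of $e$ operators, each equal to $\int\sum_k\partial^2_{e_k\delta_q}\tau(dq)$ or to some $\partial_{\phi\tau}$. The result has the form
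\[
\int\Phi(b;q_1,\dots,q_e)\,\tau(dq_1)\cdots\tau(dq_e),
\]
with $\Phi$ independent of $\tau$. For every $j$, the norm of $\Phi(\cdot\,;q)$ in $C^j(\{|b|\le2r\})$ is integrable against $\sigma^{\otimes e}$. For $\tau=\sigma$, the result vanishes if some factor $\partial_{\phi\sigma}$ is present.
\end{Lemma}

\begin{proof}
The form of the result is clear from the definitions. For the bound we may take the $q_i$ distinct. Suppose first that $O$ is a matrix coefficient, not necessarily gauge invariant. Iterating \eqref{eq:psi} expresses $\Phi$ as a finite sum over forests rooted on $\Gamma$, with edges $B_b$, in which each $q_i$ labels at most two leaves.

Take absolute values and integrate over the $q_i$ first. A point that labels one leaf gives a bounded factor. A point that labels leaves at two different vertices $x,y$ gives at most $C\ell(|x-y|)$. If both leaves are at one cubic vertex $x$, then the factor is
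\[
N\big(B_b(x,q)e_k\big)=O\big(\ell(|x-q|)/|x-q|\big),
\]
because $N$ vanishes on the leading term, which is a scalar $1$-form times $e_k$. This factor is integrable in $q$. The remaining integral is finite by \eqref{eq:Holder}. These bounds are uniform for complex $b$ with $|b|\le3r$, so Cauchy's estimates control the derivatives in $b$.

For smooth $O$, the chain rule expresses $\Phi$ as a finite sum of such terms, multiplied by derivatives of $O$ at the holonomy of $a+\alpha_b$. Finally, a factor $\partial_{\phi\sigma}$ produces the leaf $B_b\phi$, and this is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm1}(i)]
Define
\[
w_n(O;b)=\frac1{n!}\,\cL_\sigma^nO.
\]
This depends only on the $2n$-jet of $O$ at the holonomy of $a+\alpha_b$, and it is continuous in $O$. For polynomial $O$, the preceding proof shows that it is holomorphic for $|b|<3r$.

Expand $\alpha_b$ and $B_b$ in powers of $b$, and integrate over the $q_i$ first. For $x\neq y$,
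\[
\int\sum_kB(x,q)e_k\otimes B(y,q)e_k\;\sigma(dq)=P_0(x,y).
\]
At a cubic vertex, the regulated self-contraction equals $\int\sum_kN(BE_{\eps/2}(x,q)e_k)\,\sigma(dq)$. By Lemma \ref{Lem:kernels}(i) and (ii), the integrand is $O(|x-q|^{-1})$ uniformly in $\eps$. So the limiting self-contraction, which is given by $R_0(x,x)$, equals $\int\sum_kN(B(x,q)e_k)\,\sigma(dq)$.

Therefore $\sum_n\lam^nw_n(W;b)$ is the diagrammatic expansion of the expectation in \eqref{eq:limit} with $m=m_0$. Proposition \ref{Prop:limit} completes the proof.
\end{proof}

\section{Exact Asymptotics vs. Perturbation Theory}\label{Sec:Asymp}

For real $b$, Lemma \ref{Lem:iso} shows that $a+\alpha_b$ has curvature $\mu(b)\sigma$. We use the standard slice theorem and Kuranishi model \cite[Section 4.2]{DK}, \cite{Hue}, in the following form. After decreasing $r$:
\begin{itemize}
\item if $|b|,|b'|\le2r$, every gauge transformation taking $a+\alpha_b$ to $a+\alpha_{b'}$ lies in $G_a$, and hence takes $b$ to $b'$;
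\item the set $\cU_a=\{[a+\alpha_b]:|b|<r,\ \mu(b)=0\}$ is open in $\cM$.
\end{itemize}
This fixes $r$ and $\cU_a$. They do not depend on $Q$.

\subsection{Holonomy is a symplectic map}

Fix a nonempty set $Q$, and put $A=a+\alpha(b,X)$.

\begin{Lemma}\label{Lem:flat}
On $\Sigma\setminus Q$ we have $*F_A=\mu(b)-\Pi\xi_X$. For tangent vectors $u,v$ to the space of parameters $(b,X)$,
\[
\int_\Sigma\ip{\partial_uA\wedge\partial_vA}=\int_\Sigma\ip{\partial_ub\wedge\partial_vb}.
\]
\end{Lemma}

\begin{proof}
The form $\alpha-b$ and its derivatives in the parameters have the shape $B(\xi_{X'}+f)$ with $f=O(\dist(\cdot,Q)^{-5/4})$. Write such a form as $-*d_af'$. Near $q_i$ we have $f'=O(|\log|z||)$, and the component of $d_af'$ tangent to the circles $|z|=\text{const}$ is $O(|z|^{-1/4})$. The wedge product of two such forms is integrable. The boundary terms in the proof of Lemma \ref{Lem:iso}, taken on small circles, tend to zero. So that lemma holds for these forms as well.

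This proves the second assertion, and it shows that $\Pi N(\alpha)=\mu(b)$. The first assertion follows from $*d_a\alpha=(1-\Pi)(\xi_X-N(\alpha))$.
\end{proof}

We now add a frame $p_i\in\mathcal P_{q_i}$ at each source. The flat trivializations identify $p_i$ with an element of $G$. The space of triples $(b,X,p)$ is open in $\cH^1\times\prod_iT^*\mathcal P_{q_i}$, and it carries the symplectic form
\begin{equation}\label{eq:Omega0}
\Omega_0=\Omega_{\cH}+\sum_id\ip{X_i,dp_i\,p_i^{-1}},\qquad\Omega_{\cH}(u,v)=\int\ip{u\wedge v}.
\end{equation}
The Hodge star is an orthogonal complex structure on $\cH^1$, so the Liouville measure is $db\prod_idX_i\,dp_i$. The group $G_a$ acts freely, with moment map $\mu(b)-\Pi\xi_X$. Let $\cY$ be the zero set of this moment map. On $\cY$, the connection $A$ is flat away from $Q$.

Near $q_i$ we have $A=X_i\,d\vartheta/2\pi+O(|z|^{-1/4})$, so the radial component of $A$ is integrable along rays. Let $\tilde p_i(z)$ be the parallel transport of $p_i$ along the ray from $q_i$ to $z$. Then $\tilde p_i=p_i+O(|z|^{3/4})$, and the same estimate holds for derivatives in the parameters. By flatness, transport along a circular arc, written in the frame $\tilde p_i$, does not depend on the radius. Letting the radius tend to zero, we find that $\tilde p_i$ is smooth on the punctured disk, and that in this frame
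\begin{equation}\label{eq:normal}
A=\big(\Ad_{p_i}^{-1}X_i\big)\frac{d\vartheta}{2\pi}.
\end{equation}
Restricting $A$ and the frames $\tilde p_i$ to $\Sigma'$ gives a smooth map
\[
\mathrm{hol}:\cY/G_a\to\cR,
\]
under which $g_i$ is conjugate to $e^{\pm X_i}$. The two spaces have the same dimension, because $\dim\cH^1=(2h-2)\dim G+2\dim G_a$.

\begin{Lemma}\label{Lem:symp}
For this family, the form $\Omega$ of Lemma \ref{Lem:Liouville} is the restriction of $\Omega_0$ to $\cY$. Hence $\mathrm{hol}$ is a local diffeomorphism, and $\mathrm{hol}^*d\!\vol$ equals $\prod_iJ(X_i)$ times the Liouville measure of the symplectic quotient $\cY/G_a$.
\end{Lemma}

\begin{proof}
For $u$ tangent to $\cY$, let $f_u$ be a smooth section over $\Sigma\setminus Q$ that equals $(\partial_u\tilde p_i)\tilde p_i^{-1}$ on a disk around each $q_i$. In a gauge where the frames are fixed, the variation of $A$ is $\partial_uA+d_Af_u$. By \eqref{eq:normal} this is a multiple of $d\vartheta$ on the disks. The integral defining $\Omega$ is therefore unchanged when the removed disks shrink.

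By Stokes' theorem,
\[
\Omega(u,v)=\int_{\Sigma'}\ip{\partial_uA\wedge\partial_vA}+\int_{\partial\Sigma'}\Big(\ip{f_u,\partial_vA+d_Af_v}-\ip{f_v,\partial_uA}\Big).
\]
As the disks shrink, the first term tends to $\Omega_{\cH}(u,v)$ by Lemma \ref{Lem:flat}. Put $\theta_i=dp_i\,p_i^{-1}$, so that $f_u\to\theta_i(u)$ at $q_i$. The boundary circles run clockwise around the $q_i$. By \eqref{eq:normal}, the $i$th boundary term tends to
\[
-\big\langle\theta_i(u),\,\partial_vX_i-[\theta_i(v),X_i]\big\rangle+\ip{\theta_i(v),\partial_uX_i}.
\]
This equals $d\ip{X_i,\theta_i}(u,v)$, since $d\theta_i(u,v)=[\theta_i(u),\theta_i(v)]$. Thus $\Omega=\Omega_0|_{\cY}$. The remaining assertions follow from Lemma \ref{Lem:Liouville}, applied to local sections of $\cY\to\cY/G_a$.
\end{proof}

\subsection{Atomic area measures}

Let $O$ be as in Theorem \ref{Thm1}(ii). Choose a smooth radial function $\chi(b)$ with compact support in $|b|<2r$ that equals $1$ for $|b|\le r$. For $\tau$ atomic or equal to $\sigma$, define
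\[
I_{j,l}(\tau)=\frac{\lam^l}{j!\,l!}\int\chi(b)\,e^{-|\mu(b)|^2/2\lam}\,\big(\partial_{\mu(b)\tau}^{\,j}\cL_\tau^{\,l}O\big)(b)\,db.
\]
The last factor of the integrand is $O(|\mu(b)|^j)$. Hence $I_{j,l}(\tau)=O(\lam^{l+j/2})$.

\begin{Proposition}\label{Prop:atomic}
Let $\tau=\sum_is_i\delta_{q_i}$ be a probability measure with all $s_i>0$ that charges every face. For every $L$,
\[
\frac{Z^\tau_\lam(O)}{c_\lam}=\sum_{j+2l<L}I_{j,l}(\tau)+O(\lam^{L/2}).
\]
\end{Proposition}

\begin{proof}
Let $\cY_\delta$ be the part of $\cY$ where $|b|<2r$ and $|X|<\delta$. By the slice theorem, $\mathrm{hol}$ is injective on the compact set
\[
\{X=0,\ \mu(b)=0,\ |b|\le2r\}/G_a.
\]
It is a local diffeomorphism, so it is injective near this set. Thus, for small $\delta$, it maps $\cY_\delta/G_a$ diffeomorphically onto an open subset of $\cR$.

Since $\supp O\cap\cM\subset\cU_a$, this open set contains every point of $\supp O$ at which all $g_i=1$. On the rest of $\supp O$, the tuple $(g_i)$ stays away from the identity. That part therefore contributes $O(e^{-c/\lam})$ to the integral in Lemma \ref{Lem:atomic}. For small $\delta$, the observable also vanishes on the part of $\cY_\delta$ where $|b|\ge r$. So we may insert the factor $\chi(b)$.

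We integrate over the symplectic quotient by integrating over all $(b,X,p)$ against $\vol(G_a)^{-1}\delta(\mu(b)-\Pi\xi_X)$. Apply Lemma \ref{Lem:symp}. The factors $J(X_i)$ combine with the heat kernels as in \eqref{eq:heat}, and each frame $p_i$ integrates to $\vol(G)$. Up to $O(e^{-c/\lam})$, we obtain
\[
Z_\lam^\tau(O)=\frac{\vol(G)^{2-2h}e^{\lam|\rho|^2/2}}{\vol(G_a)}\int\chi(b)\,\E\Big[\delta\big(\mu(b)-\Pi\xi_X\big)\,1_{|X|<\delta}\,O\big(a+\alpha(b,X)\big)\Big]db,
\]
where the $X_i$ are independent centered Gaussians of covariance $\lam s_i$.

Parallel sections have constant length, and $\sum_is_i=1$. Hence $\Pi\xi_X$ is a centered Gaussian in $\cH^0$ of covariance $\lam$. Its density at $\mu(b)$ is $(2\pi\lam)^{-\dim G_a/2}e^{-|\mu(b)|^2/2\lam}$. Conditionally on $\Pi\xi_X=\mu(b)$, the vector $X$ is Gaussian with
\[
\E X_i=s_i\,\mu(b)(q_i),\qquad
\mathrm{Cov}(X_i,X_{i'})=\lam\Big(s_i\delta_{ii'}-s_is_{i'}\sum_\phi\phi(q_i)\otimes\phi(q_{i'})\Big).
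\]
So the conditional expectation of a polynomial in $X$ is found by applying $\exp(\partial_{\mu(b)\tau}+\lam\cL_\tau)$ and setting $X=0$.

Replace $1_{|X|<\delta}\,O(a+\alpha(b,X))$ by its Taylor polynomial in $X$ of degree less than $L$. The remainder is $O(|X|^L)$, and its conditional expectation is $O(|\mu(b)|^L+\lam^{L/2})$. After multiplication by $e^{-|\mu(b)|^2/2\lam}$, this is $O(\lam^{L/2})$.
\end{proof}

\subsection{From atoms to the area form}

The error in Proposition \ref{Prop:atomic} is not uniform as the atoms collide. We therefore pass to $\sigma$ one coefficient at a time. We use the following consequence of resolution of singularities \cite{Jea}, \cite[Chapter 7]{AGV}, which holds for any nonnegative polynomial in place of $|\mu|^2$. There are an integer $D\ge1$ and distributions $T_{s,i}$, with $s\in D^{-1}\mathbb Z_{\ge0}$ and $0\le i\le\dim\cH^1$, such that
\begin{equation}\label{eq:Laplace}
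\int e^{-|\mu(b)|^2/2\lam}f(b)\,db\sim\sum_{s,i}T_{s,i}(f)\,\lam^s(\log\lam)^i
\end{equation}
for every smooth $f$ supported in $|b|\le2r$.

\begin{proof}[Proof of Theorem \ref{Thm1}(ii)]
Fix $(s,i)$. Let $C(\tau)$ be the coefficient of $\lam^s(\log\lam)^i$ in the expansion of $\sum_{j,l}I_{j,l}(\tau)$. Only the finitely many terms with $j+2l\le2s$ contribute. By Lemma \ref{Lem:integrable}, the distributions in \eqref{eq:Laplace} commute with the integrals over the sources. Since $\tau$ has mass one, we may add dummy variables and symmetrize. We obtain an integer $M$ and a symmetric function $\Psi$ on $(\Sigma\setminus\Gamma)^M$ such that
\[
C(\tau)=\int\Psi\,d\tau^{\otimes M},
\]
both for atomic $\tau$ and for $\tau=\sigma$.

Suppose that $\tau$ is atomic and charges every face. By Proposition \ref{Prop:atomic}, $C(\tau)$ is the corresponding coefficient of $Z^\tau_\lam(O)/c_\lam$. So it depends only on the masses $t_F=\tau(F)$. Taking one atom in each face shows that it equals $\Theta(t)$, for a homogeneous polynomial $\Theta$ of degree $M$.

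Now let $q_1,\dots,q_M$ be distinct points off $\Gamma$. Let $\tau$ be $\sum_is_i\delta_{q_i}$ plus one further atom in each face. The identity
\[
\int\Psi\,d\tau^{\otimes M}=\Theta\big((\tau(F))_F\big)
\]
holds for positive weights of total mass one. Both sides are homogeneous polynomials of degree $M$ in the weights, so it holds for all weights. Set the further weights equal to zero and compare the coefficients of $s_1\cdots s_M$. If $F(q)$ denotes the face containing $q$, we get
\[
M!\,\Psi(q_1,\dots,q_M)=\frac{\partial^M\Theta}{\partial t_{F(q_1)}\cdots\partial t_{F(q_M)}}.
\]
The measure $\sigma^{\otimes M}$ is carried by tuples of distinct points off $\Gamma$. Integrating, we find
\[
C(\sigma)=\frac1{M!}\Big(\sum_F\sigma(F)\frac{\partial}{\partial t_F}\Big)^M\Theta=\Theta\big((\sigma(F))_F\big).
\]

On the other hand, $Z_\lam(O)=Z_\lam^\tau(O)$ when $\tau$ has one atom of mass $\sigma(F)$ in each face $F$. Hence $Z_\lam(O)/c_\lam$ has the same asymptotic expansion as $\sum_{j,l}I_{j,l}(\sigma)$. By Lemma \ref{Lem:integrable}, $I_{j,l}(\sigma)=0$ for $j>0$. Also
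\[
I_{0,l}(\sigma)=\lam^l\int\chi(b)\,e^{-|\mu(b)|^2/2\lam}\,w_l(O;b)\,db=O(\lam^l).
\]
In the region $r\le|b|\le2r$, the function $w_l(O;\cdot)$ vanishes near $\mu^{-1}(0)$. This region thus contributes $O(e^{-c/\lam})$, and \eqref{eq:main} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm1}(iii)]
Cover the compact space $\cM$ by finitely many sets $\cU_{a_j}$. Choose smooth observables $\chi_j$ with $\supp\chi_j\cap\cM\subset\cU_{a_j}$ and with $\sum_j\chi_j=1$ near $\cM$. The observable $(1-\sum_j\chi_j)W$ vanishes near $\cM$, so it contributes $O(e^{-c/\lam})$ to $Z_\lam(W)$. Apply (ii) and \eqref{eq:Laplace} to each $\chi_jW$.

The same argument applies to $W=1$. Since $Z_\lam(1)\ge1$, the quotient $\ip{W}_\Sigma$ is determined to all orders. The exact quantities depend on the metric only through the areas of the faces, and this gives the independence statement.
\end{proof}

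\subsection{The sphere}\label{Sec:Thm2}

\begin{proof}[Proof of Theorem \ref{Thm2}]
(i) Existence follows from Proposition \ref{Prop:limit}. On $S^2$ the space $\cM$ is a point and $\cH^1=0$. So Theorem \ref{Thm1}(ii) applies to $W$ itself and gives $Z_\lam(W)\sim c_\lam\sum_n\lam^nw_n(W)$. Since $w_n(1)=0$ for $n>0$, the assertion follows.

(ii) By \eqref{eq:limit}, the left side of \eqref{eq:anomaly} is
\[
\frac{m-m_0}2\,\mathrm{Cov}\big(W,(\alpha,\Cas\alpha)\big)+O(\lam^3).
\]
The part of $W$ that is linear in $\alpha$ involves only the component of $\alpha$ in the center of $\g$. This component is independent of $(\alpha,\Cas\alpha)$, so it does not contribute.

Put $\beta=B\xi$. The quadratic part of $W$ is, to leading order, $\frac12\tr_V(Y^2)$, where by Stokes' theorem $Y=\int_{\partial R}\beta=\int u\,\xi\,\sigma$. The covariance of a component of $Y$ with the same component of $\beta$ is $\lam Bu$. Wick's theorem now gives
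\[
\mathrm{Cov}\big(\tfrac12\tr_V(Y^2),(\beta,\Cas\beta)\big)=-\lam^2c_V\|Bu\|^2=-\lam^2c_V\,(u,\Delta^{-1}u).
\]
This proves \eqref{eq:anomaly}.

(iii) The hypothesis gives $c_V>0$, and $(u,\Delta^{-1}u)>0$. So the first assertion follows from (i) and (ii).

For the second, use the height $x_3$ and the longitude $\varphi$ on the round sphere. The diffeomorphisms $f_j(x_3,\varphi)=(x_3,\varphi+jx_3)$ preserve area. Let $R$ be a hemisphere whose boundary passes through the poles. The functions $u\circ f_j^{-1}$ tend weakly to zero in $L^2$, by the Riemann-Lebesgue lemma. Since $\Delta^{-1}$ is compact, the positive numbers
\[
\big(u\circ f_j^{-1},\,\Delta^{-1}(u\circ f_j^{-1})\big)
\]
tend to zero. These are the values of the integral in \eqref{eq:anomaly} for the fixed region $R$ and the pullbacks of the round metric by the $f_j$. By (i), $\ip{W}_{C,m_0}$ is the same for all these metrics. Hence $\ip{W}_{C,m}$ is not.
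\end{proof}

\begin{Example}
Let $G=SU(2)$ with $\ip{X,Y}=-\tr XY$, and let $V=\mathbb C^2$. Then $\Cas=4$ and $c_V=12$. For a great circle on the round sphere of area one, solving Poisson's equation on each hemisphere gives $(u,\Delta^{-1}u)=(2\log2-1)/16\pi$. The expansion without a counterterm therefore exceeds the exact series by
\[
\frac{3\log2\,(2\log2-1)}{64\pi^2}\,\lam^2+O(\lam^3).
\]
\end{Example}

\section{Discussion and Further Directions}\label{Sec:Disc}

\noindent\textit{1. Other regulators.} Suppose that both propagators are multiplied by $f(\eps\Delta)$, for a cutoff function $f$. The computation in Remark \ref{Rem:gap} suggests that the correct coefficient is then
\[
\frac1{8\pi}\int_0^\infty f(t)\big(1-f(t)\big)\frac{dt}t.
\]
In particular, a sharp spectral cutoff should need no counterterm. We have proved this formula only for the heat kernel.

\medskip
\noindent\textit{2. Beyond all orders.} Theorem \ref{Thm1} is an asymptotic statement, and we have not estimated the growth of $w_n$ with $n$. Nor have we treated the expansions about non-flat Yang-Mills connections, which should account for the exponentially small terms.

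\medskip
\noindent\textit{3. Boundaries and rough loops.} Lemma \ref{Lem:Liouville} already allows boundary circles. An extension to surfaces with boundary would need boundary conditions for which Lemma \ref{Lem:iso} survives. An extension to general rectifiable loops would need error bounds that are uniform in the graph.

\appendix

\section{A Volume Computation}\label{App:vol}

\begin{proof}[Proof of Lemma \ref{Lem:Liouville}]
Fix $A$, let $S$ be the set of base points, and put $y_i=\ad Y_i$. Consider the $d_A$-closed $1$-forms $\eta$ that restrict to $\dot Y_i(\eta)\,ds$ on the $i$th circle, with $\dot Y_i(\eta)\in\g$ constant. Let $\mathcal T$ be the space of these forms, modulo the forms $d_Af$ with $f|_{\partial\Sigma'}=0$. Since $(e^{y_i}-1)/y_i$ is invertible, the natural map
\[
\mathcal T\to H^1(\Sigma',S)=T_A\cR
\]
is an isomorphism. The volume element of $\cR$ is the Euclidean one in the coordinates $\int_e\eta$, where $e$ runs over a basis of the groupoid. We must show that the form $\Omega(\eta,\eta')=\int\ip{\eta\wedge\eta'}$ has determinant $\prod_iJ(Y_i)^{-2}$ in these coordinates.

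Let $\partial_+$ be the union of the boundary arcs $0\le s\le\frac12$, and let $\partial_-$ be the union of the arcs $\frac12\le s\le1$. Both retract onto $S$. So we can choose $\eta^\pm=\eta-d_Af^\pm$, with $f^\pm|_S=0$, such that $\eta^\pm$ vanishes along $\partial_\pm$. The intersection pairing
\[
\mathcal I(\eta,\eta')=\int_{\Sigma'}\ip{\eta^-\wedge\eta'^+}
\]
does not depend on these choices.

We claim that $\det\mathcal I=\pm1$. Build $\Sigma'$ from a collar of $\partial_-$ by attaching $1$-handles. The cores of the handles form one basis of the groupoid, and the cocores, which end on $\partial_+$, form another. The class with period $v$ on one core and zero on the others is represented by $v$ times a Thom form of the cocore. Its pairing with $\eta'^+$ is $\pm\ip{v,\int_{\text{cocore}}\eta'^+}$. So, in the two bases, the matrix of $\mathcal I$ is block diagonal with orthogonal blocks. This proves the claim.

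By Stokes' theorem,
\[
\mathcal I(\eta,\eta')=\Omega(\eta,\eta')-\int_{\partial\Sigma'}\ip{f^-,\eta'^+}+\int_{\partial\Sigma'}\ip{\eta,f'^+}.
\]
On the $i$th circle, $\eta'^+$ is supported in $[\frac12,1]$. There $f^-$ agrees with the solution of $(\partial_s+y_i)\tilde f=\dot Y_i(\eta)$ with $\tilde f(1)=0$, namely
\[
\tilde f(s)=\frac{1-e^{(1-s)y_i}}{y_i}\,\dot Y_i(\eta).
\]
Replace $f^-$ by $\tilde f$ on all of $[0,1]$ and integrate by parts, using $f'^+(0)=f'^+(1)=0$. The terms containing $f'^+$ cancel, and we are left with
\[
\mathcal I(\eta,\eta')=\Omega(\eta,\eta')+\sum_i\big\langle\varphi(y_i)\dot Y_i(\eta),\dot Y_i(\eta')\big\rangle,\qquad\varphi(y)=\frac{e^y-1-y}{y^2}.
\]

For $v=(v_i)\in\g^n$, let $v^\#\in\mathcal T$ be the class of $d_Af$, where $f=v_i$ on the $i$th circle. Then $\dot Y_i(v^\#)=y_iv_i$ and $\Omega(v^\#,\eta')=\sum_i\ip{v_i,\dot Y_i(\eta')}$. Hence
\[
\mathcal I(\eta,\eta')=\Omega\big(\eta+(\varphi(y)\dot Y(\eta))^\#,\ \eta'\big).
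\]
The identity $\det(1+UV)=\det(1+VU)$ now gives
\[
\pm1=\det\Omega\cdot\prod_i\det\big(1+y_i\varphi(y_i)\big)=\det\Omega\cdot\prod_i\det\frac{e^{y_i}-1}{y_i}.
\]
Since $\tr y_i=0$, the $i$th determinant on the right equals $J(Y_i)^2$. The sign is positive, because $\Omega$ is real and skew.
\end{proof}

\section{Kernel Estimates}\label{App:kernel}

\begin{proof}[Proof of Lemma \ref{Lem:kernels}]
Write $\mathcal D=*d_a\otimes*d_a$, with one factor acting on each variable of a kernel. The spectral theorem gives
\begin{equation}\label{eq:reps}
BE_\eps=-\int_\eps^\infty*d_aE_t\,dt,\qquad P_\eps=\int_\eps^\infty(t-\eps)\,\mathcal DE_t\,dt.
\end{equation}
For $t\ge1$, the integrands decay exponentially in every $C^j$ norm. For $t\le1$ we use the short time expansion of the heat kernel \cite[Chapter 2]{BGV}. It gives
\[
|\nabla^jE_t(x,y)|\le Ct^{-1-j/2}e^{-c|x-y|^2/t}.
\]
Integrating these bounds in \eqref{eq:reps} proves (i).

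The expansion is local, and $a$ is locally trivial. So near the diagonal $E_t-E^0_t=O(t^\infty)$ in every $C^j$ norm. Together with \eqref{eq:reps}, this proves (ii).

For (iii), let $E_t^1$ be the heat kernel on real $1$-forms. Near the diagonal, it differs from $E^0_t$ times Levi-Civita transport by $O(t^{-1/2}e^{-c|x-y|^2/t})$. We may therefore replace $E^0_\eps$ by $E^1_\eps$ and integrate over all of $\Sigma$, at a cost of $O(\eps^{1/2}|\log\eps|)$. Since $P^0_\eps E^1_\eps=P^0_{2\eps}$, the left side of (iii) becomes
\[
P^0_\eps(x,x)-P^0_{2\eps}(x,x)=\int_\eps^{2\eps}\int_s^\infty\mathcal DE_t^0(x,x)\,dt\,ds.
\]
Differentiating the leading term $(4\pi t)^{-1}e^{-|x-y|^2/4t}$ of the heat kernel gives
\[
\mathcal DE_t^0(x,x)=\frac{\mathrm{id}}{8\pi t^2}+O(t^{-3/2}),\qquad t\le1.
\]
The inner integral is thus $\mathrm{id}/8\pi s+O(s^{-1/2})$. The outer integral is $\frac{\log2}{8\pi}\,\mathrm{id}+O(\eps^{1/2})$.
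\end{proof}

\begin{thebibliography}{99}

\bibitem{AMW} A. Alekseev, E. Meinrenken and C. Woodward, \textit{Duistermaat-Heckman measures and moduli spaces of flat bundles over surfaces}, Geom. Funct. Anal. 12 (2002); arXiv:math/9903087.

\bibitem{AT} A. Alekseev and C. Torossian, \textit{Kontsevich deformation quantization and flat connections}, Comm. Math. Phys. 300 (2010); arXiv:0906.0187.

\bibitem{AGV} V. I. Arnold, S. M. Gusein-Zade and A. N. Varchenko, \textit{Singularities of Differentiable Maps, Volume II}, Birkh\"auser, 1988.

\bibitem{BGV} N. Berline, E. Getzler and M. Vergne, \textit{Heat Kernels and Dirac Operators}, Springer, 1992.

\bibitem{BT} M. Blau and G. Thompson, \textit{Quantum Yang-Mills theory on arbitrary surfaces}, Internat. J. Modern Phys. A 7 (1992).

\bibitem{Cam} R. Camporesi, \textit{Harmonic analysis and propagators on homogeneous spaces}, Phys. Rep. 196 (1990).

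\bibitem{CCHS} A. Chandra, I. Chevyrev, M. Hairer and H. Shen, \textit{Langevin dynamic for the 2D Yang-Mills measure}, Publ. Math. IH\'ES 136 (2022).

\bibitem{DN} N. V. Dang and E. Nohra, \textit{Semiclassical analysis for Yang-Mills random connections on compact surfaces}, arXiv:2607.19037.

\bibitem{DK} S. K. Donaldson and P. B. Kronheimer, \textit{The Geometry of Four-Manifolds}, Oxford University Press, 1990.

\bibitem{Dri} B. Driver, \textit{YM$_2$: continuum expectations, lattice convergence, and lassos}, Comm. Math. Phys. 123 (1989).

\bibitem{For} R. Forman, \textit{Small volume limits of 2-d Yang-Mills}, Comm. Math. Phys. 151 (1993).

\bibitem{GP} S. Giombi and V. Pestun, \textit{Correlators of local operators and 1/8 BPS Wilson loops on $S^2$ from 2d YM and matrix models}, arXiv:0906.1572.

\bibitem{GM} W. Goldman and J. Millson, \textit{The deformation theory of representations of fundamental groups of compact K\"ahler manifolds}, Publ. Math. IH\'ES 67 (1988).

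\bibitem{Gri} L. Griguolo, \textit{The instanton contributions to Yang-Mills theory on the torus: localization, Wilson loops and the perturbative expansion}, arXiv:hep-th/9811050.

\bibitem{Hit} N. Hitchin, \textit{Frobenius manifolds}, in Gauge Theory and Symplectic Geometry, Kluwer, 1997.

\bibitem{Hue} J. Huebschmann, \textit{The singularities of Yang-Mills connections for bundles on a surface. I. The local model}, Math. Z. 220 (1995).

\bibitem{IM} R. Iraso and P. Mnev, \textit{Two-dimensional Yang-Mills theory on surfaces with corners in Batalin-Vilkovisky formalism}, arXiv:1806.04172.

\bibitem{Jea} P. Jeanquartier, \textit{D\'eveloppement asymptotique de la distribution de Dirac attach\'ee \`a une fonction analytique}, C. R. Acad. Sci. Paris 271 (1970).

\bibitem{Jef} L. Jeffrey, \textit{Extended moduli spaces of flat connections on Riemann surfaces}, Math. Ann. 298 (1994).

\bibitem{Levy} T. L\'evy, \textit{Yang-Mills measure on compact surfaces}, Mem. Amer. Math. Soc. 166 (2003).

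\bibitem{Liu} K. Liu, \textit{Heat kernel and moduli space}, Math. Res. Lett. 3 (1996).

\bibitem{Mig} A. A. Migdal, \textit{Recursion equations in gauge field theories}, Sov. Phys. JETP 42 (1975).

\bibitem{Ngu} T. Nguyen, \textit{Quantum Yang-Mills theory in two dimensions: exact versus perturbative}, arXiv:1508.06305.

\bibitem{Nic} H. Nicolai, \textit{On a new characterization of scalar supersymmetric theories}, Phys. Lett. B 89 (1980).

\bibitem{Sen} A. Sengupta, \textit{Gauge theory on compact surfaces}, Mem. Amer. Math. Soc. 126 (1997).

\bibitem{Wit1} E. Witten, \textit{On quantum gauge theories in two dimensions}, Comm. Math. Phys. 141 (1991).

\bibitem{Wit2} E. Witten, \textit{Two dimensional gauge theories revisited}, J. Geom. Phys. 9 (1992).

\end{thebibliography}

\end{document}
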